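\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{thm*}{Theorem}

\renewcommand{\epsilon}{\varepsilon}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\dminus}{\mathbin{\dot{-}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fG}{\mathfrak G}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\rej}{\mathsf{rej}}
\DeclareMathOperator{\SL}{SL}
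\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}

\title[Universal Theories of $\mathrm C^*$-Algebras are not Computable]{The Universal Theory of a Non-Subhomogeneous $\mathrm C^*$-Algebra is not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By storing the counters of a Minsky machine in the central character of a representation of a property~(T) group, we show that every \cstar-algebra with a computable universal theory is subhomogeneous. In particular, the Cuntz algebra $\mathcal O_2$, the algebra $B(\ell^2)$, and all infinite-dimensional simple \cstar-algebras have undecidable universal theories. We also show that no locally universal \cstar-algebra has a computable presentation. This removes the trace from the theorems of Arulseelan and Manzoor, and the proof uses neither $\mathsf{MIP}^*=\mathsf{RE}$ nor $\mathsf{MIP}^{\mathsf{co}}=\mathsf{coRE}$. Assuming the compression theorem behind the latter result, we extend their undecidability theorem from locally universal tracial von Neumann algebras to all those not of type~I, and so to every $\mathrm{II}_1$ factor.
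\end{abstract}

\maketitle

\section{Introduction}

The Kirchberg Embedding Problem (KEP) asked whether the Cuntz algebra $\mathcal O_2$ is \textbf{locally universal}, that is, whether its norm ultrapowers contain all separable \cstar-algebras \cite{GS}. It is the operator norm counterpart of the Connes Embedding Problem, which was refuted by way of computability theory in \cite{JNVWY}. Goldbring and Hart \cite{GH} turned that refutation into the undecidability of the universal theory of the hyperfinite $\mathrm{II}_1$ factor, and applied it to certain \cstar-algebras through their traces.

Arulseelan and Manzoor \cite{AM} treated the opposite extreme. Assuming Lin's theorem $\mathsf{MIP}^{\mathsf{co}}=\mathsf{coRE}$ \cite{Lin}, they proved that locally universal tracial von Neumann algebras, and locally universal tracial \cstar-algebras, have neither computable universal theories nor computable presentations. They left open whether the trace can be dispensed with. Fox, Goldbring and Hart \cite{FGH} had earlier studied the hypothesis that some locally universal \cstar-algebra is computably presented, which is a weakening of a positive answer to KEP.

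KEP was recently answered in the negative by OpenAI \cite{OAI}, who exhibited a group \cstar-algebra that has no unital embedding in an ultrapower of a nuclear \cstar-algebra. That theorem makes no assertion about computability. It leaves open whether $\mathcal O_2$ has a computable universal theory, and whether some non-nuclear algebra could be both locally universal and computably presented. Our main result settles these questions together. Turing machines are run on the empty input, and they either accept, reject, or run forever.

\begin{thm*}
From a Turing machine $M$ one can compute a restricted universal sentence $\sigma_M$ in the language of \cstar-algebras, with values in $[0,1]$, such that:
\begin{itemize}
\item If $M$ accepts, then $\sigma_M^{\cA}=1$ for every $\cA$ that is not subhomogeneous.
\item If $M$ rejects, then $\sigma_M^{\cA}=0$ for every $\cA$.
\item If $M$ runs forever, then $\sigma_M^{B(\ell^2)}=1$, while $\sigma_M^{\cA}=0$ for every exact $\cA$.
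\end{itemize}
\end{thm*}

Thus a single sentence provides operator norm analogues of both $\mathsf{MIP}^*=\mathsf{RE}$ (for exact algebras) and $\mathsf{MIP}^{\mathsf{co}}=\mathsf{coRE}$ (for locally universal ones). It also applies to all the algebras in between:

\begin{thm*}
A \cstar-algebra whose universal theory is computable is subhomogeneous. A simple \cstar-algebra has a computable universal theory if and only if it is finite-dimensional.
\end{thm*}

\begin{thm*}
No locally universal \cstar-algebra has a computable presentation. More precisely, an oracle computes a presentation of some locally universal \cstar-algebra if and only if it computes the halting problem.
\end{thm*}

These theorems are unconditional, and they contain the results of \cite{AM} on tracial \cstar-algebras. We also show that subhomogeneity is not sufficient for computability (Proposition~\ref{prop:converse}).

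Our proof builds on a mechanism from \cite{OAI}. For a property~(T) group, the approximate occurrence of a finite-dimensional representation in a tuple of operators improves itself, so it survives any number of finite-index inductions. The spectral gap and induction steps of Lemma~\ref{lem:step} are those of \cite[Sections 3 and 5]{OAI}, and Lemma~\ref{lem:exact} adapts \cite[Section 4]{OAI}, which follows Wassermann \cite{Was}. We add two things. First, we use a group with infinite centre, on which induction and restriction shift the digits of a central character. This gives a memory that can be tested by polynomial relations and that does not accumulate errors. (Computing with the digits of a real number is an old idea; see \cite{Moo}.) Second, our relations can be switched on one step at a time. An accepting computation therefore fits in the cone over a matrix algebra, and no projections are needed.

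Finally we return to von Neumann algebras. Here, like \cite{AM}, we depend on Lin's preprint. We use its compression theorem, rather than only the equality of complexity classes, in a variant of Lin's recursion.

\begin{thm*}
Assume Lin's compression theorem (Fact~\ref{fact:lin}). A tracial von Neumann algebra whose universal theory is computable is of type~I. In particular, no $\mathrm{II}_1$ factor has a computable universal theory.
\end{thm*}

\section{Preliminaries}

We refer to \cite{Mem} for the model theory of \cstar-algebras and to \cite{BO} for exactness. Algebras and embeddings need not be unital. Variables range over the closed unit ball. A \textbf{restricted universal sentence} has the form $\sup_{\bar x}\psi(\bar x)$, where $\psi$ is built from rational constants and norms of $*$-polynomials over $\mathbb Q(i)$ without constant term. The connectives allowed are $\max$, sums, rational scalings and $a\dminus b=\max(a-b,0)$. Adding a symbol for the unit or for a trace only adds sentences, so our undecidability results persist in those languages.

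We write $\sigma^{\cA}$ for the value of $\sigma$ in $\cA$. Recall that $\cA$ embeds in an ultrapower of $\mathcal B$ exactly when $\sigma^{\cA}\le\sigma^{\mathcal B}$ for all restricted universal $\sigma$.

\begin{definition}
Let $\cA$ be a \cstar-algebra.
\begin{itemize}
\item Its universal theory is \textbf{computable} if some algorithm approximates $\sigma^{\cA}$ to any requested accuracy, given a restricted universal sentence $\sigma$.
\item A \textbf{presentation} of $\cA$ is a generating sequence. Its \textbf{rational points} are the $*$-polynomials over $\mathbb Q(i)$ in the generators. It is \textbf{computable} if some algorithm approximates the norm of a given rational point to any requested accuracy.
\item $\cA$ is \textbf{subhomogeneous} if the dimensions of its irreducible representations have a finite upper bound.
\end{itemize}
\end{definition}

Given a computable presentation of $\cA$, one can enumerate the sentences with $\sigma^{\cA}>\frac12$ by searching through tuples of rational points of norm less than $1$. The same holds relative to an oracle.

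The next lemma is a standard form of Glimm's lemma.

\begin{lem}\label{lem:cone}
If $\cA$ is not subhomogeneous, then for every $d$ there is a $*$-homomorphism $\psi\colon C_0((0,1],M_d)\to\cA$ with $\norm{\psi(a)}\ge\norm{a(1)}$ for all $a$.
\end{lem}

\begin{proof}
Apply Kadison's transitivity theorem to an irreducible representation of dimension at least $d$. This gives a \cstar-subalgebra $\mathcal B\subseteq\cA$ that surjects onto $M_d$. The cone $C_0((0,1],M_d)$ is projective \cite[Theorem 10.2.1]{Lor}, so evaluation at $1$ lifts to $\mathcal B$.
\end{proof}

All group representations are unitary. A group generated by a finite set $S$ has \textbf{property~(T)} if there is $\kappa\in(0,1]$ with the following property. Whenever a representation $\pi$ has a vector $\xi$ with $\max_{s\in S}\norm{\pi(s)\xi-\xi}<\kappa\norm\xi$, it has a nonzero invariant vector. It follows that every vector $\xi$ lies within $\kappa^{-1}\max_s\norm{\pi(s)\xi-\xi}$ of an invariant one.

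We write $\HS(V,H)$ for the Hilbert--Schmidt operators from $V$ to $H$, with the unnormalized norm $\norm{\cdot}_2$.

\section{Counter Machines and their Consequences}

\subsection{Counters as Central Characters}

Let $\Gamma_0\le\SL_5(\Z)$ be the group of block matrices
\[
(a,g,b,c)=\begin{pmatrix}1&a&c\\0&g&b\\0&0&1\end{pmatrix},
\]
where $g\in\SL_3(\Z)$, $a$ is an integer row, $b$ is an integer column, and $c\in\Z$. The element $z=(0,I,0,1)$ is central. The map
\[
\varphi(a,g,b,c)=(a,g,4b,4c)
\]
is conjugation by a diagonal matrix, so it is an injective endomorphism. We have $\varphi(z)=z^4$ and $\varphi(\Gamma_0)\cap\langle z\rangle=\langle z^4\rangle$. The subgroup $\varphi(\Gamma_0)\langle z\rangle=\{b\equiv0\bmod4\}$ has index $64$.

\begin{lem}
The group $\Gamma_0$ is finitely presented and has property~(T).
\end{lem}

\begin{proof}
It is an extension of $\SL_3(\Z)$ by a finitely generated nilpotent group, so it is finitely presented. The subgroups $P=\{b=0,c=0\}$ and $P'=\{a=0,c=0\}$ are isomorphic to $\Z^3\rtimes\SL_3(\Z)$, which has property~(T) \cite[Example 1.7.4]{BHV}. Every power of $z$ is a commutator of an element of $P$ with an element of $P'$. Hence every element of $\Gamma_0$ is a product of six elements of $P\cup P'$.

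A representation of $\Gamma_0$ with almost invariant vectors therefore has a unit vector moved by at most $\frac1{10}$ under all of $P\cup P'$, and so by at most $\frac6{10}$ under all of $\Gamma_0$. The point of least norm in the closed convex hull of its orbit is nonzero and invariant.
\end{proof}

Put $\Gamma=\Gamma_0^3$, which is again finitely presented with property~(T). For $j=1,2,3$, let $z_j$ be the copy of $z$ in the $j$th factor, and let $\varphi_j$ act as $\varphi$ on that factor and as the identity on the others. Put $\Lambda_j=\varphi_j(\Gamma)\langle z_j\rangle$. We fix the following data for the rest of the paper:
\begin{itemize}
\item a finite symmetric generating set $S$ containing $z_1,z_2,z_3$;
\item a finite set $R$ of words in the alphabet $S$, including each $ss^{-1}$, such that the relations $r=1$ for $r\in R$ present $\Gamma$;
\item a constant $\kappa$ for $S$ as above, and $\delta=\kappa^2/(10|S|)$.
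\end{itemize}

We represent the integer $m\ge0$ by the scalar
\[
\lambda_m=\exp\Bigl(2\pi i\,\frac{1-4^{-m}}3\Bigr).
\]
These scalars are distinct, $\lambda_0=1$, and $\lambda_{m+1}^4=\lambda_m$. For $m\ge1$, the scalar $\lambda_m$ lies on the closed arc $I=\{e^{it}:\frac\pi2\le t\le\frac{2\pi}3\}$. We will use that
\begin{equation}\label{eq:arc}
|\mu-i|\le\tfrac23\quad\text{and}\quad|i^l\mu-i|\ge1\qquad(\mu\in I,\ l=1,2,3).
\end{equation}
A nonzero finite-dimensional representation $\rho$ of $\Gamma$ \textbf{stores} $(m_1,m_2,m_3)$ if $\rho(z_j)=\lambda_{m_j}1$ for each $j$.

A \textbf{counter machine} has three counters, initially zero, and finitely many states, including a start state $q_0$ and halting states $\acc$ and $\rej$. Each non-halting state $q$ carries one of two instructions, which we regard as edges leaving $q$.
\begin{itemize}
\item Increment counter $j$ and go to $q'$. This is one edge, of kind $\mathsf{inc}_j$.
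\item If counter $j$ is zero, go to $q'$; otherwise decrement it and go to $q''$. These are two edges, of kinds $\mathsf{zero}_j$ and $\mathsf{dec}_j$.
\end{itemize}
Given a non-halting state and the counter values, exactly one edge is \textbf{enabled}.

By \cite[Chapter 14]{Min}, a Turing machine can be converted effectively into a machine with the same outcome that uses only two counters. We increment the third counter after each of its instructions. So we may assume that the third counter tends to infinity along an infinite run.

To each edge $e$ we attach two endomorphisms of $\Gamma$:
\[
(\alpha_e,\beta_e)=
\begin{cases}
(\mathrm{id},\mathrm{id})&\text{for }\mathsf{zero}_j,\\
(\varphi_j,\mathrm{id})&\text{for }\mathsf{dec}_j,\\
(\mathrm{id},\varphi_j)&\text{for }\mathsf{inc}_j.
\end{cases}
\]
Suppose that $\rho$ acts on $V$ and stores $(m_1,m_2,m_3)$, and that $e$ is enabled at these values. We define a representation $\rho^e$ on a space $V^e$, together with an isometry $J\colon V\to V^e$.

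For the first two kinds of edge, put $\rho^e=\rho\circ\alpha_e$ and $J=1$. For $\mathsf{inc}_j$, define a representation of $\Lambda_j$ by
\[
\tilde\rho(\varphi_j(g)z_j^l)=\lambda_{m_j+1}^{\,l}\,\rho(g).
\]
This is well defined because $\varphi_j(\Gamma)\cap\langle z_j\rangle$ is generated by $z_j^4=\varphi_j(z_j)$, and $\lambda_{m_j+1}^4=\lambda_{m_j}$. Let $\rho^e=\operatorname{Ind}_{\Lambda_j}^\Gamma\tilde\rho$, and let $J$ be the inclusion of the summand at the identity coset.

In all three cases, $\rho^e$ stores the updated counter values, and
\begin{equation}\label{eq:J}
J\rho(\alpha_e(g))=\rho^e(\beta_e(g))J\qquad(g\in\Gamma).
\end{equation}

Suppose that the machine runs through states $q_0,q_1,\dots$ along edges $e_0,e_1,\dots$. Let $\rho_0$ be the trivial representation on $V_0=\C$, and let $\rho_{n+1}=\rho_n^{e_n}$, with isometries $J_n\colon V_n\to V_{n+1}$. Then $\rho_n$ stores the counter values at time $n$.

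\subsection{Universal Sentences for Machines}

We associate a finite system of $*$-polynomial equations to a counter machine. Its variables are $h_q$ and $x_{q,s}$ for states $q$ and $s\in S$, then $v_e$ and $y_e$ for edges $e$, and one more variable $w$.

For a word $r=s_1\cdots s_l$, write $x_q[r]=x_{q,s_1}\cdots x_{q,s_l}$. For each $g\in\Gamma$, fix a nonempty word representing $g$, of length one when $g\in S$. Let $x_q(g)$ be the corresponding product. The equations are as follows, for all $s\in S$ and $r\in R$.
\begin{enumerate}[(R1)]
\item For each state $q$:\quad $h_q=h_q^*$,\quad $h_qx_{q,s}=x_{q,s}h_q$,\quad $x_q[r]h_q=h_q$.
\item For each state $q\ne\acc$:\quad $h_q=\sum_e v_e^*v_e$, summed over the edges leaving $q$. In particular, $h_{\rej}=0$.
\item For each edge $e$ from $q$ to $q'$:\quad $h_{q'}v_e=v_e$,\quad $v_e\,x_q(\alpha_e(s))=x_{q'}(\beta_e(s))\,v_e$.
\item For each edge $e$ from $q$ to $q'$, according to its kind:
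\begin{align*}
\mathsf{zero}_j&:\quad v_e\,x_{q,z_j}=v_e,\\
\mathsf{dec}_j&:\quad v_e\,x_{q,z_j}=iv_e+\tfrac23y_ev_e,\\
\mathsf{inc}_j&:\quad x_{q',z_j}\,v_e=iv_e+\tfrac23y_ev_e.
\end{align*}
\item $h_{q_0}w=w$ and $x_{q_0,s}w=w$.
\end{enumerate}
An \textbf{$\epsilon$-solution} is a tuple of contractions for which the two sides of every equation differ by at most $\epsilon$ in norm. A \textbf{solution} is a $0$-solution.

\begin{lem}\label{lem:complete}
If the machine accepts, then for some $d$ there is a solution in $C_0((0,1],M_d)$ with $\norm{w(1)}=1$. If it runs forever, then there is a solution in $B(\ell^2)$ with $\norm w=1$.
\end{lem}

\begin{proof}
Let $V=\bigoplus_nV_n$, summed over all times of the run, and let $P_n$ be the projection onto $V_n$. Extend $\rho_n(s)$ and $J_n$ by zero to operators on $V$.

If the machine accepts at time $T$, choose $[0,1]$-valued functions $f_{-1},f_0,\dots,f_{T+1}$ in $C_0((0,1])$ such that $f_{-1}(1)=1$ and $f_{n+1}=1$ wherever $f_n\ne0$. Put $f=f_{T+1}$. If the run is infinite, let $f$ and all the $f_n$ be the scalar $1$. Define
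\[
w=f_{-1}P_0,\qquad h_q=\sum_{n:\,q_n=q}f_nP_n,\qquad x_{q,s}=f\sum_{n:\,q_n=q}\rho_n(s),\qquad v_e=\sum_{n:\,e_n=e}f_n^{1/2}J_n.
\]
If $e_n$ changes a counter, let $\mu_n=\lambda_m\in I$, where $m$ is the larger of the values of that counter before and after the step. Put
\[
y_e=\tfrac32f\sum_{n:\,e_n=e}(\mu_n-i)P_{n+1}
\]
for edges of kinds $\mathsf{inc}_j$ and $\mathsf{dec}_j$, and $y_e=0$ otherwise. Infinite sums converge strongly. All these elements are contractions; for $y_e$ this follows from \eqref{eq:arc}.

Equations (R1) and (R5) hold because $f=1$ wherever some $f_n$ in these formulas is nonzero, and $f_0f_{-1}=f_{-1}$. The $J_n$ have orthogonal ranges, so $v_e^*v_e=\sum_{n:\,e_n=e}f_nP_n$. This gives (R2), since the run never enters $\rej$. Equation (R3) follows from $f_{n+1}f_n^{1/2}=f_n^{1/2}$ and \eqref{eq:J}. Finally, (R4) holds because $\rho_n$ stores the counter values at time $n$.
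\end{proof}

We next show that every approximate solution has to contain the whole run.

\begin{definition}
Fix an $\epsilon$-solution on a Hilbert space $H$. A representation $\rho$ of $\Gamma$ on a finite-dimensional space $V$ is \textbf{present at} the state $q$ if there is $\xi\in\HS(V,H)$ with $\norm\xi_2=1$ such that
\[
\norm{h_q\xi-\xi}_2\le\delta\quad\text{and}\quad\norm{x_{q,s}\xi-\xi\rho(s)}_2\le\delta\qquad(s\in S).
\]
\end{definition}

The same $\delta$ appears in the hypothesis and in the conclusion of the next lemma. This is what allows it to be iterated indefinitely.

\begin{lem}\label{lem:step}
There is $\epsilon_0>0$, independent of the machine, such that the following holds for every $\epsilon_0$-solution. Suppose that $\rho$ stores $(m_1,m_2,m_3)$ and is present at a non-halting state $q$. Let $e$ be the enabled edge, and let $q'$ be its target. Then $\rho^e$ is present at $q'$.
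\end{lem}

\begin{proof}
Suppose not. For each $k$, take a counterexample consisting of a machine, a $\frac1k$-solution on a space $H_k$, and a representation $\rho^{(k)}$ on $V^{(k)}$ whose presence is witnessed by $\xi_k$. After passing to a subsequence, the enabled edge always has the same kind and concerns the same counter $j$. Write $\alpha,\beta$ for its endomorphisms, and let $m(k)$ be the value of counter $j$.

We use only the variables attached to $q$, to $q'$, and to the one or two edges leaving $q$. We name them uniformly in $k$, writing $h,x_s$ for those at $q$ and $h',x'_s$ for those at $q'$.

Fix a nonprincipal ultrafilter $\cU$, and let $\mathcal H$ be the Hilbert space ultraproduct of the spaces $\HS(V^{(k)},H_k)$. Our variables act on $\mathcal H$ by left multiplication. They act as contractions, and they satisfy their equations exactly. They commute with the representation
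\[
U(g)(\eta_k)_k=\bigl(\eta_k\,\rho^{(k)}(g)^{-1}\bigr)_k
\]
of $\Gamma$. We have $U(z_j)=\lambda^{-1}1$, where $\lambda=\lim_\cU\lambda_{m(k)}$.

\emph{Step 1: an exactly invariant vector.} By (R1), the subspace $\mathcal K=(\ker h)^\perp$ reduces each $x_s$, and $x[r]=1$ on $\mathcal K$ for $r\in R$. On $\mathcal K$, the contractions $x_s$ and $x_{s^{-1}}$ are inverse to each other, so they are unitary. They therefore define a representation $\pi$ of $\Gamma$ on $\mathcal K$, which commutes with $U$ and $h$. In the same way we obtain $\pi'$ on $\mathcal K'=(\ker h')^\perp$.

Let $\xi=(\xi_k)_k$. The vector $h\xi\in\mathcal K$ has norm at least $1-\delta$, and
\[
\norm{\pi(s)U(s)h\xi-h\xi}\le\norm{x_sU(s)\xi-\xi}\le\delta<\kappa(1-\delta)\qquad(s\in S).
\]
By property~(T), there is a nonzero $\eta\in\mathcal K$ with $\pi(g)U(g)\eta=\eta$ for all $g\in\Gamma$. In particular, $x_{z_j}\eta=\lambda\eta$.

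\emph{Step 2: the correct edge is taken.} Since $h\eta\ne0$, equation (R2) shows that the variable $v$ of some edge leaving $q$ satisfies $v\eta\ne0$. We claim that this is the enabled edge. There is nothing to prove for an increment, so suppose that the instruction is a test.

If the counter is zero, then $\lambda=1$. For the $\mathsf{dec}_j$ edge, (R4) gives $(1-i)v\eta=\frac23yv\eta$. As $\sqrt2>\frac23$, this forces $v\eta=0$. If the counter is nonzero, then $\lambda\in I$, so $\lambda\ne1$. For the $\mathsf{zero}_j$ edge, (R4) gives $(\lambda-1)v\eta=0$, and again $v\eta=0$. This proves the claim.

Put $\zeta=v\eta\ne0$, where $v$ belongs to the enabled edge. By (R3),
\begin{equation}\label{eq:zeta}
h'\zeta=\zeta\quad\text{and}\quad\pi'(\beta(g))U(\alpha(g))\zeta=\zeta
\end{equation}
for $g\in S$, and hence for all $g\in\Gamma$.

If the edge has kind $\mathsf{zero}_j$ or $\mathsf{dec}_j$, then $\beta=\mathrm{id}$ and $(\rho^{(k)})^e=\rho^{(k)}\circ\alpha$. By \eqref{eq:zeta}, the normalized coordinates of $\zeta$ then witness that $(\rho^{(k)})^e$ is present at $q'$ for $\cU$-almost all $k$. This is a contradiction.

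\emph{Step 3: increments.} Now $\alpha=\mathrm{id}$ and $\beta=\varphi_j$. Let $\mu=\lim_\cU\lambda_{m(k)+1}$, so that $\mu\in I$ and $\mu^4=\lambda$. By \eqref{eq:zeta}, we have $\pi'(z_j)^4\zeta=\lambda\zeta$. So $\zeta=\sum_{l=0}^3\zeta^{(l)}$, where $\zeta^{(l)}$ is the component of $\zeta$ in the $i^l\mu$-eigenspace of $\pi'(z_j)$.

Equation (R4) gives $\norm{(\pi'(z_j)-i)\zeta}\le\frac23\norm\zeta$. By \eqref{eq:arc}, it follows that $\zeta^{(0)}\ne0$. The spectral projections of $\pi'(z_j)$ commute with $h'$, $U$ and $\pi'(\Gamma)$, so $\zeta^{(0)}$ also satisfies \eqref{eq:zeta}. Write $\zeta^{(0)}=(\zeta_k)_k$. Combining \eqref{eq:zeta} with $\pi'(z_j)\zeta^{(0)}=\mu\zeta^{(0)}$ gives
\begin{equation}\label{eq:Lambda}
\pi'(\gamma)\zeta^{(0)}=\bigl(\zeta_k\,\tilde\rho^{(k)}(\gamma)\bigr)_k\qquad(\gamma\in\Lambda_j).
\end{equation}

Let $t_1,\dots,t_{64}$ represent the left cosets of $\Lambda_j$, and write $\nu_k=(\rho^{(k)})^e$. The space of $\nu_k$ is the orthogonal sum of the ranges of the isometries $\nu_k(t_l)J$. So we can define an operator $\theta_k$ from this space to $H_k$ by
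\[
\theta_k\,\nu_k(t_l)J=x'(t_l)\,\zeta_k\qquad(l=1,\dots,64),
\]
where the right side is computed in the $k$th solution. Then $\lim_\cU\norm{\theta_k}_2=8\norm{\zeta^{(0)}}>0$ and $\lim_\cU\norm{h'\theta_k-\theta_k}_2=0$.

Given $s\in S$ and $l$, write $st_l=t_{l'}\gamma$ with $\gamma\in\Lambda_j$. Then
\[
x'_s\theta_k\,\nu_k(t_l)J=x'_s\,x'(t_l)\,\zeta_k,\qquad
\theta_k\nu_k(s)\,\nu_k(t_l)J=x'(t_{l'})\,\zeta_k\,\tilde\rho^{(k)}(\gamma).
\]
By \eqref{eq:Lambda}, both sequences represent the vector $\pi'(st_l)\zeta^{(0)}$ of $\mathcal H$. Summing squared norms over $l$, we get $\lim_\cU\norm{x'_s\theta_k-\theta_k\nu_k(s)}_2=0$. Thus $\theta_k/\norm{\theta_k}_2$ witnesses that $\nu_k$ is present at $q'$ for $\cU$-almost all $k$. This is again a contradiction.
\end{proof}

The last ingredient limits what can be present in an exact algebra. It is the nuclear finiteness lemma of \cite{OAI}, with nuclearity weakened to exactness and unitaries to contractions.

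\begin{lem}\label{lem:exact}
Let $\cA\subseteq B(H)$ be exact, and let $x_s\in\cA$ be contractions for $s\in S$. For $n\in\mathbb N$, let $\nu_n$ be a representation of $\Gamma$ on a finite-dimensional space $W_n$. Suppose that there are unit vectors $\xi_n\in\HS(W_n,H)$ with $\norm{x_s\xi_n-\xi_n\nu_n(s)}_2\le\delta$ for all $s$. Then infinitely many of the $\nu_n$ have a common irreducible subrepresentation.
\end{lem}

\begin{proof}
We may assume that $\cA$ contains $1_H$. Represent $\mathcal C=\prod_nB(\overline W_n)/\bigoplus_nB(\overline W_n)$ faithfully and unitally on a space $K$. Let $\nu(g)\in\mathcal C$ be the class of $(\overline{\nu_n}(g))_n$. Exactness of $\cA$ implies that an element $(a_n)_n$ of $\cA\otimes_{\min}\prod_nB(\overline W_n)$ has image of norm $\limsup_n\norm{a_n}$ in $\cA\otimes_{\min}\mathcal C$. Apply this to $4|S|-D_n$, where
\[
D_n=\sum_{s\in S}\bigl|x_s\otimes\overline{\nu_n}(s)-1\bigr|^2.
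\]
Under the identification $\HS(W_n,H)=H\otimes\overline W_n$, the hypothesis gives $\min\operatorname{spec}D_n\le|S|\delta^2$. So the same bound holds for the image of $(D_n)_n$. Hence there is a unit vector $\xi\in H\otimes K$ such that the vectors $\xi_s=(x_s\otimes\nu(s))\xi$ satisfy
\[
\norm{\xi_s-\xi}\le2|S|\delta=\kappa^2/5.
\]

Let $T$ be the density operator on $K$ given by $\Tr(Tb)=\langle(1\otimes b)\xi,\xi\rangle$, and let $T_s=\nu(s)T\nu(s)^*$. Since $x_s^*x_s\le1$, for $0\le b\le1$ we have
\[
\Tr(T_sb)\ge\langle(1\otimes b)\xi_s,\xi_s\rangle\ge\Tr(Tb)-2\kappa^2/5.
\]
Both $T$ and $T_s$ have trace one, so $\norm{T_s-T}_1\le4\kappa^2/5$. The Powers--St\o rmer inequality \cite[Lemma 4.1]{PS} now gives
\[
\norm{\nu(s)T^{1/2}\nu(s)^*-T^{1/2}}_2^2\le\norm{T_s-T}_1<\kappa^2.
\]
By property~(T), some nonzero Hilbert--Schmidt operator commutes with $\nu(\Gamma)$. Its absolute value has a nonzero finite-dimensional eigenspace. So $\nu$ contains $\overline\omega$ for some finite-dimensional irreducible representation $\omega$.

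It follows that $\sum_s|\omega(s)\otimes\nu(s)-1|^2$ has a kernel. Apply the norm formula above with a matrix algebra in place of $\cA$. It shows that
\[
\liminf_n\ \min\operatorname{spec}\sum_s|\omega(s)\otimes\overline{\nu_n}(s)-1|^2=0.
\]
By property~(T) again, $\omega\otimes\overline{\nu_n}$ has a nonzero invariant vector for infinitely many $n$. For these $n$, the representation $\nu_n$ contains $\omega$.
\end{proof}

We now assemble the three lemmas.

\begin{thm}\label{thm:main}
From a Turing machine $M$ one can compute a restricted universal sentence $\sigma_M$ in the language of \cstar-algebras, with values in $[0,1]$, such that:
\begin{enumerate}[(a)]
\item If $M$ accepts, then $\sigma_M^{\cA}=1$ for every $\cA$ that is not subhomogeneous.
\item If $M$ rejects, then $\sigma_M^{\cA}=0$ for every $\cA$.
\item If $M$ runs forever, then $\sigma_M^{B(\ell^2)}=1$, while $\sigma_M^{\cA}=0$ for every exact $\cA$.
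\end{enumerate}
\end{thm}

\begin{proof}
Convert $M$ into a counter machine. Let $\Sigma_M$ be the set of differences of the two sides of the equations (R1)--(R5). Fix an integer $C$ with $1/C\le\min(\epsilon_0,\delta/2)$, and put
\[
\sigma_M=\sup_{\bar x}\Bigl(\bigl(2\norm w\dminus1\bigr)\dminus C\max_{p\in\Sigma_M}\norm{p(\bar x)}\Bigr),
\]
where $\bar x$ lists all the variables, including $w$. The integer $C$, and the finitely many words in $S$ that are used, do not depend on $M$. So the map $M\mapsto\sigma_M$ is computable.

A solution in $\cA$ with $\norm w=1$ gives $\sigma_M^{\cA}=1$. Thus (a) follows from Lemmas~\ref{lem:complete} and~\ref{lem:cone}, and the first half of (c) follows from Lemma~\ref{lem:complete}.

Now suppose that $\sigma_M^{\cA}>0$, and represent $\cA$ faithfully on $H$. Then $\cA$ contains a $\frac1C$-solution with $\norm w>\frac12$. Choose a unit vector $u\in H$ with $\norm{wu}>\frac12$. By (R5), the vector $wu/\norm{wu}$ witnesses that $\rho_0$ is present at $q_0$. By Lemma~\ref{lem:step} and induction, $\rho_n$ is present at $q_n$ at every time $n$ of the run.

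Presence at $\rej$ would give $\norm{h_{\rej}}\ge1-\delta$, whereas (R2) gives $\norm{h_{\rej}}\le\delta/2$. So $M$ does not reject, which proves (b).

If the run is infinite, then some state $q$ is visited infinitely often. If $\cA$ were exact, Lemma~\ref{lem:exact} applied to $(x_{q,s})_s$ would show that infinitely many $\rho_n$ share an irreducible subrepresentation. These $\rho_n$ would all take the same value at $z_3$. That is impossible, because the third counter tends to infinity and the $\lambda_m$ are distinct. This completes (c).
\end{proof}

\section{Applications to Computable Continuous Model Theory}

\subsection{Locally Universal Models}

Given a Turing machine $M$, let $M^+$ and $M^-$ be the machines that run $M$ and then accept or reject, respectively, if it halts. Let $\cS$ be a locally universal \cstar-algebra. Every separable subalgebra of $B(\ell^2)$ embeds in an ultrapower of $\cS$. So Theorem~\ref{thm:main} gives
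\begin{equation}\label{eq:core}
\sigma_{M^-}^{\cS}=\begin{cases}1&\text{if $M$ does not halt,}\\0&\text{if $M$ halts.}\end{cases}
\end{equation}
This is the main theorem of \cite{AM} with the trace removed. In particular, the values of universal sentences in $\cS$ cannot be effectively approximated from below.

\begin{thm}\label{thm:pres}
An oracle computes a presentation of some locally universal \cstar-algebra if and only if it computes the halting problem. In particular, no such algebra has a computable presentation.
\end{thm}

\begin{proof}
An oracle that computes a presentation of $\cS$ can enumerate the sentences with $\sigma^{\cS}>\frac12$. By \eqref{eq:core}, it enumerates the machines that do not halt, so it decides the halting problem.

Conversely, list the universal \cstar-algebras generated by finitely many contractions subject to finitely many relations $\norm{p(\bar x)}\le c$, with $p$ and $c$ rational. Let $\cS$ be their $c_0$-direct sum. Norms of rational points in these algebras can be effectively approximated from above, uniformly \cite[Theorem 3.3]{Fox}. So the halting problem computes a presentation of $\cS$.

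To see that $\cS$ is locally universal, take a tuple $\bar a$ of contractions in any \cstar-algebra, and rational polynomials $p_1,\dots,p_l$. Choose rationals $c_k$ slightly larger than $\norm{p_k(\bar a)}$. In the summand with relations $\norm{p_k(\bar x)}\le c_k$, we have $\norm{p_k(\bar a)}\le\norm{p_k(\bar x)}\le c_k$. Hence $\sigma^{\cA}\le\sigma^{\cS}$ for every $\cA$ and every restricted universal $\sigma$.
\end{proof}

So the hypothesis studied in \cite{FGH} is false. Since $\mathcal O_2$ has a computable presentation \cite{Fox}, we also recover the failure of KEP proved in \cite{OAI}.

The same conclusions hold for the tracial \cstar-algebras of \cite[Section 4.3]{AM}, whose traces are not required to be faithful. Indeed, every \cstar-algebra embeds in one with a tracial state, namely the direct sum of its unitization with $\C$. So a locally universal tracial \cstar-algebra is locally universal as a \cstar-algebra. The two theorems of that section therefore hold without assuming $\mathsf{MIP}^{\mathsf{co}}=\mathsf{coRE}$.

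\subsection{Results on Computability of Universal Theories}

Recall Kleene's theorem that the accepting and the rejecting machines are \textbf{computably inseparable}: no decidable set contains all the former and none of the latter.

\begin{thm}\label{thm:all}
If a \cstar-algebra $\cA$ is not subhomogeneous, then its universal theory is not computable. If $\cA$ is also exact, then $\sigma_{M^+}^{\cA}$ equals $1$ when $M$ halts and $0$ otherwise.
\end{thm}

\begin{proof}
By parts (a) and (b) of Theorem~\ref{thm:main}, approximating $\sigma_M^{\cA}$ to within $\frac14$ would separate the accepting machines from the rejecting ones. The second statement follows from parts (a) and (c).
\end{proof}

The first statement applies to $B(\ell^2)$, the Calkin algebra and $\mathrm C^*(\mathbb F_2)$. Both statements apply to $\mathcal O_2$, the compact operators, the Jiang--Su algebra and $\mathrm C^*_r(\mathbb F_2)$.

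\begin{cor}
A simple \cstar-algebra has a computable universal theory if and only if it is finite-dimensional.
\end{cor}

\begin{proof}
A simple subhomogeneous algebra is a matrix algebra. The universal theory of $M_d$ is computable by searching finite nets of its unit ball.
\end{proof}

The algebras $M_d$ show that the conclusion of Theorem~\ref{thm:all} cannot be improved to a fixed bound on the dimensions of irreducible representations. One might instead hope that every subhomogeneous algebra has a computable universal theory. This fails already in dimension two.

\begin{prop}\label{prop:converse}
There are continuum many universal theories of \cstar-algebras all of whose irreducible representations are two-dimensional. In particular, some of them are not computable.
\end{prop}

\begin{proof}
For a prime $p$, let $X_p=S^5/(\Z/p)$ be the standard lens space, where $S^5\subseteq\C^3$. Let $L_p$ be the line bundle on $X_p$ of which the coordinate functions $u_1,u_2,u_3$ are sections. The class $c_1(L_p)^2$ generates $H^4(X_p;\Z)\cong\Z/p$. Let $\cA_p$ be the algebra of sections of $\operatorname{End}(L_p\oplus\C)$. For a nonempty set $P$ of primes, let $\cA_P$ be the $c_0$-sum of the $\cA_p$ with $p\in P$.

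Say that an algebra $\cA$ has property $(*_p)$ if it contains orthogonal projections $e\ne0$ and $f$, and elements $a_k\in e\cA f$ and $b_k\in e\cA e$ for $k=1,2,3$, such that
\[
\sum_{k,l}b_k(a_ka_l^*)^pb_l^*\quad\text{is invertible in }e\cA e.
\]
The algebra $\cA_p$ has this property. Take $e,f$ to be the coordinate projections, $a_k=u_k$ and $b_k=\overline{u_k}^{\,p}e$. The sum is then $(\sum_k|u_k|^{2p})^2e$. Moreover, $(*_p)$ passes from an ultrapower of $\cA$ to $\cA$, because orthogonal projections lift and invertibility is an open condition. So $(*_p)$ depends only on the universal theory.

Suppose that $\cA_P$ has $(*_p)$. Then so does some summand $\cA_r$ with $r\in P$. Since $X_r$ is connected and $e,f$ are both nonzero there, they split $L_r\oplus\C$ into line bundles $E$ and $F$. The $a_k$ are sections of $G=\operatorname{Hom}(F,E)$, and the displayed sum is $|\sum_kb_ka_k^{\otimes p}|^2e$. So $G^{\otimes p}$ is trivial, and $p\,c_1(G)=0$. On the other hand,
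\[
c_1(G)^2=c_1(E\oplus F)^2-4c_2(E\oplus F)=c_1(L_r)^2
\]
has order $r$. Hence $r=p$. Thus the universal theory of $\cA_P$ determines $P$.
\end{proof}

\subsection{Consequences for Tracial von Neumann Algebras}

We finish with the analogue of Theorem~\ref{thm:all} in the $2$-norm, using the language of \cite{AM}. Lemma~\ref{lem:step} needs errors that are small in operator norm, so here we use non-local games instead. The results of this subsection, and only these, depend on \cite{Lin}.

A \textbf{verifier} is a pair of Turing machines that, given an index $n$, sample the questions and check the answers of a game $\fG_n$. We take from \cite{Lin} the notions of a synchronous conditionally linear (CL) verifier, its level, and an oracularizable strategy. Perfect strategies are understood to be synchronous, and $\omega^{\mathrm{co}}$ is the commuting operator value. The following is the part of \cite[Theorem 6.5]{Lin} that we assume. What matters is that one algorithm serves both models of entanglement.

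\begin{fact}\label{fact:lin}
For all $\alpha,k\in\mathbb N$, there is an algorithm that sends each pair $\mathcal V$ of Turing machines to a synchronous CL verifier $\mathcal V^c$ of level $7$, whose running time at index $n$ is polylogarithmic in $n$. Suppose that $\mathcal V$ is a synchronous CL verifier of level less than $k$, with running time at most $n^\alpha$ for large $n$. Then for all large $n$, the games $\fG_n$ of $\mathcal V$ and $\fG_n^c$ of $\mathcal V^c$ satisfy:
\begin{enumerate}[(i)]
\item If $\fG_n$ has a perfect oracularizable strategy in the tensor product model, then so does $\fG_n^c$.
\item If $\omega^{\mathrm{co}}(\fG_n)\le\frac12$, then $\omega^{\mathrm{co}}(\fG_n^c)\le\frac12$.
\end{enumerate}
\end{fact}

For a synchronous game $\fG$ with question distribution $\mu$ and decider $D$, and a tracial von Neumann algebra $(\cN,\tau)$, put
\[
\val_{\cN}(\fG)=\sup\sum_{x,y,a,b}\mu(x,y)D(a,b|x,y)\,\tau(e_x^ae_y^b).
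\]
The supremum is over families of projection-valued measures $(e_x^a)_a$ in $\cN$. Such families give commuting operator strategies, so $\val_{\cN}(\fG)\le\omega^{\mathrm{co}}(\fG)$. By \cite[Section 3.2]{AM}, an algorithm for the universal theory of $\cN$ computes $\val_{\cN}(\fG)$ from $\fG$.

\begin{prop}\label{prop:games}
Assume Fact~\ref{fact:lin}. From a Turing machine $M$ one can compute a synchronous game $\fG_M$ such that:
\begin{itemize}
\item If $M$ accepts, then $\val_{M_d}(\fG_M)=1$ for some $d$.
\item If $M$ rejects, then $\val_{\cN}(\fG_M)\le\frac12$ for every $\cN$.
\end{itemize}
\end{prop}

\begin{proof}
We follow the recursion of \cite{Lin}, with two halting outcomes. As there, fix synchronous CL games $\fG^{\acc}$ and $\fG^{\rej}$, the first with a perfect deterministic strategy and the second with commuting value at most $\frac12$. Take $k$ larger than $7$ and than their levels.

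Number the machines, and let $\langle M,t\rangle\ge t$ be the Cantor pairing. By the recursion theorem, there is a verifier $\mathcal V$ that acts as follows at index $n=\langle M,t\rangle$. It simulates $M$ for $t$ steps. If $M$ has accepted or rejected, it plays $\fG^{\acc}$ or $\fG^{\rej}$, respectively. Otherwise it computes the description of $\mathcal V^c$ and plays $\fG^c_{\langle M,t+1\rangle}$.

The output of the compression algorithm is always a CL verifier of level $7$. So $\mathcal V$ is a synchronous CL verifier of level less than $k$. The decoding and simulation take time polynomial in $n$, of a degree that does not depend on $\alpha$, and the remaining work is polylogarithmic in $n$. Choose $\alpha$ larger than this degree. Then (i) and (ii) hold for all $n\ge n_1$, for some constant $n_1$. There is only one verifier, so $n_1$ does not depend on $M$.

Put $\fG_M=\fG_{\langle M,n_1\rangle}$. If $M$ accepts, then $\fG_{\langle M,t\rangle}=\fG^{\acc}$ from the halting time on. Downward induction on $t\ge n_1$, using (i), gives a perfect synchronous tensor product strategy for $\fG_M$. By \cite{KPS}, such a strategy comes from a trace on a finite-dimensional \cstar-algebra. One of the matrix summands of that algebra then gives value $1$. If $M$ rejects, the same induction using (ii) gives $\omega^{\mathrm{co}}(\fG_M)\le\frac12$.
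\end{proof}

\begin{thm}
Assume Fact~\ref{fact:lin}. If a tracial von Neumann algebra $\cN$ is not of type~I, then its universal theory is not computable.
\end{thm}

\begin{proof}
Let $\cN'$ be the type $\mathrm{II}_1$ summand of $\cN$, and let $t>0$ be the trace of its unit. Let $t_d$ be the trace of the unit of the type $\mathrm I_d$ summand. Measurements can be chosen independently on central summands, and pointwise on algebras of the form $L^\infty(X,M_d)$. Therefore
\[
\val_{\cN}(\fG)=t\val_{\cN'}(\fG)+\sum_{d\ge1}t_d\val_{M_d}(\fG).
\]
Each $\val_{M_d}(\fG)$ is computable from $\fG$. Fix $d_0$ and rationals $r_1,\dots,r_{d_0}$ such that
\[
\sum_{d\le d_0}|t_d-r_d|+\sum_{d>d_0}t_d<t/16.
\]
If the universal theory of $\cN$ were computable, these finitely many constants would let us compute $t\val_{\cN'}(\fG_M)$ to within $t/8$.

The algebra $\cN'$ contains a unital copy of every $M_d$. So by Proposition~\ref{prop:games}, the quantity $t\val_{\cN'}(\fG_M)$ equals $t$ if $M$ accepts and is at most $t/2$ if $M$ rejects. Comparing our approximation with a fixed rational in $(5t/8,7t/8)$ would separate the two cases, which is impossible.
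\end{proof}

This contains the undecidability theorems of \cite{GH} and \cite{AM}, which concern the smallest and the largest universal theory of a $\mathrm{II}_1$ factor. We do not know whether Fact~\ref{fact:lin} can be replaced by a property~(T) argument like that of Section~3.

\end{document}
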